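# Soliton Resolution for the Ward Equation in the Energy Space

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the long time behavior of all finite energy solutions of the Ward equation, the integrable chiral model for maps from $\mathbb R^{2,1}$ to $U(n)$. Nothing is assumed about the size, decay, symmetry or spectrum of the data. We attach to the data a conserved holomorphic function $a$ on the upper half plane. We prove that the energy density, as a function of the velocity $z/t$, converges to a measure that is read off from the canonical factorization of $a$. Inside every cone $|z|\le ct$ with $c<1$, and along every sequence of times, the solution splits in the energy norm into finitely many solitons. These come from the vacuum by Bäcklund transformations whose poles are the zeros of $a$. The rest of the energy moves with the speed of light. It is outgoing and dispersed along a set of times of density one, and along all times if the singular measure of $a$ has no atoms. The proof uses local conservation laws and a scaling limit in place of inverse scattering.

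## Table of Contents

1. Introduction
2. The Lax pair and smooth solutions
3. The determinant and its currents
4. The flow on the energy space
5. Decoupling
6. The scaling limit
7. Blaschke determinants and Bäcklund transformations
8. Soliton resolution

## 1. Introduction

A Bäcklund transformation adds a soliton to a given solution of an integrable equation. Terng and Uhlenbeck [TU] identified these transformations with the action of the simple elements of a rational loop group. They showed that the action is global when the Lax pair satisfies the $U(n)$-reality condition. The orbit of the vacuum consists of pure solitons, and one would like to know whether this orbit accounts for everything that does not disperse. Does an arbitrary solution break up into pure solitons and radiation as $t\to\infty$? This is the soliton resolution problem. We treat it for the model in two space dimensions to which the construction of [TU] was carried over in [DT] and [DTU].

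Let $z=(x,y)$, $u=(t+y)/2$ and $v=(t-y)/2$. The *Ward equation* [W1] for $J:\mathbb R^{2,1}\to U(n)$ is
$$\partial_v(J^{-1}J_u)=\partial_x(J^{-1}J_x).\tag{1.1}$$
It is the wave map equation with a torsion term added. It conserves the wave map energy
$$E=\tfrac12\int|\partial J|^2dz,\qquad \partial J=(J_t,J_x,J_y),\quad |X|^2=\operatorname{tr}X^*X,$$
and $E$ is invariant under dilations. Let $\mathcal E$ be the space of Cauchy data $(J,J_t)$ with $J\in H^1_{loc}(\mathbb R^2,U(n))$, $J^{-1}J_t\in u(n)$ and $E<\infty$. Strong (resp. weak) convergence in $\mathcal E$ means that $J$ converges in $L^2_{loc}$ and $\partial J$ converges strongly (resp. weakly) in $L^2$. The flow of smooth solutions has a unique continuous extension to $\mathcal E$ (Proposition 4.2). We call its orbits *finite energy solutions*.

With $A=J^{-1}J_u$ and $B=J^{-1}J_x$, the Lax pair is
$$(\lambda\partial_x-\partial_u)\psi=A\psi,\qquad(\lambda\partial_v-\partial_x)\psi=B\psi.\tag{1.2}$$
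Let $\mathbb C_+$ be the upper half plane. A *soliton with pole* $\mu\in\mathbb C_+$ is a smooth solution of finite energy for which (1.2) has a solution $\psi$ with these properties: $\psi$ is rational in $\lambda$, its only poles are $\mu$ and $\bar\mu$, $\psi(\infty)=I$, and $\psi(\bar\lambda)^*\psi(\lambda)=I$. Up to a scalar factor, such a $\psi$ is a product of simple elements $\pi^\perp+b_\mu\pi$, where $\pi$ is a Hermitian projection and
$$b_\mu(\lambda)=\frac{\lambda-\mu}{\lambda-\bar\mu}.$$
Solitons are constructed explicitly in [DT]. The velocity attached to $\mu$ is
$$\beta(\mu)=\frac{(-2\operatorname{Re}\mu,\ 1-|\mu|^2)}{1+|\mu|^2}.$$
The map $\beta$ takes $\mathbb C_+$ bijectively onto the open unit disc, and $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$ bijectively onto the unit circle.

In section 3 we define a holomorphic function $a$ on $\mathbb C_+$, the renormalized determinant of the spatial part of (1.2). Let $m(\mu)\ge0$ denote its order of vanishing at $\mu$.

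**1.1 Theorem.** *Let $J$ be a finite energy solution. Then $a$ is independent of $t$, and there is a finite positive measure $\nu$ on $\mathbb R\cup\mathbb C_+$ such that*
$$\nu|_{\mathbb C_+}=16\pi\sum_\mu m(\mu)\operatorname{Im}\mu\ \delta_\mu,\qquad a(\lambda)=\prod_\mu b_\mu(\lambda)^{m(\mu)}\exp\Big(\frac1{8\pi i}\int_{\mathbb R}\frac{d\nu(\mu)}{\lambda-\mu}\Big).\tag{1.3}$$
*For every bounded continuous function $\phi$ on $\mathbb R^2$,*
$$\lim_{t\to\infty}\frac12\int\phi(z/t)\,|\partial J(z,t)|^2dz=\frac14\int\phi(\beta(\mu))\,(1+|\mu|^{-2})\,d\nu(\mu).\tag{1.4}$$

A bounded sequence in $L^2(\mathbb R^2)$ is called *dispersed* if it tends weakly to zero after any sequence of translations and $L^2$-preserving dilations. Equivalently, it tends to zero in $\dot B^{-1}_{\infty,\infty}$. A sequence of $1$-forms is called *outgoing* if its values on $\partial_t+\partial_r$ and on $r^{-1}\partial_\theta$ tend to zero in $L^2(\mathbb R^2)$.

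**1.2 Theorem.** *Let $J$ be a finite energy solution, and let $t_k\to\infty$ be any sequence. After passing to a subsequence, there are at most countably many nonconstant solitons $S_i$, points $z_{ik}$, scales $s_{ik}>0$, and integers $I_k$ increasing to the number of solitons, such that*
$$\partial J(z,t_k)=\sum_{i\le I_k}\frac1{s_{ik}}(\partial S_i)\Big(\frac{z-z_{ik}}{s_{ik}},0\Big)+R_k(z),$$
*and the following hold.*

*(i) $S_i$ has a single pole $\mu_i$, determinant $b_{\mu_i}^{m_i}$, and energy $4\pi m_i(1+|\mu_i|^{-2})\operatorname{Im}\mu_i$. If $m_i=1$, it is a traveling wave with velocity $\beta(\mu_i)$. For each $\mu\in\mathbb C_+$ we have $\sum_{\mu_i=\mu}m_i=m(\mu)$.*

*(ii) $z_{ik}/t_k\to\beta(\mu_i)$ and $s_{ik}/t_k\to0$. For $i\ne j$,*
$$\frac{s_{ik}}{s_{jk}}+\frac{s_{jk}}{s_{ik}}+\frac{|z_{ik}-z_{jk}|}{s_{ik}}\to\infty.\tag{1.5}$$

*(iii) $\|R_k\|_{L^2(|z|\le ct_k)}\to0$ for every $c<1$, and $\frac12\|R_k\|_2^2\to E(J)-\sum_iE(S_i)$.*

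*(iv) There is a set $\mathcal T\subset(0,\infty)$ of density one, depending only on $J$, such that $R_k$ is dispersed and outgoing whenever all $t_k$ lie in $\mathcal T$. If $\nu$ has no atom on $\mathbb R$, one can take $\mathcal T=(0,\infty)$.*

The zeros of $a$ are discrete, so only finitely many solitons lie in a cone $|z|\le ct$ with $c<1$.

**1.3 Remark.** Three things are not claimed. We do not prove that $R_k$ is asymptotic to one fixed free wave. When $\nu$ has a real atom, we do not exclude concentration on the light cone at times outside $\mathcal T$. When $m_i>1$, we do not prove that $S_i$ is a traveling wave; solitons with a multiple pole need not be [W2].

The inverse scattering transform for (1.1) was developed in [MZ], [V], [FI], [DTU] and [Wu], for decaying data that are small or have regular scattering data. In that setting Fokas and Ioannidou [FI] pointed out that the poles should govern the long time behavior. For rough data, the published theory of the underlying monopole equation is local and subcritical ([Cz], [BC]). For wave maps on $\mathbb R^{2,1}$ without symmetry, the formation of solitons is known along selected sequences of times ([ST], [Gr]). Resolution for all times is known in the equivariant class [JL]. On the line, generic solutions of the focusing nonlinear Schrödinger equation are treated in [BJM], and recent results for other integrable equations are in [GGM] and [TT].

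Our method has three steps.

1. For each $\lambda$ with large imaginary part we construct a conserved current, controlled in $L^1$ by the energy, whose total charge is $-8\pi i\,a'/a$.
2. We blow the solution down. Where the limiting energy has no atoms, the equation is effectively linear. At an atom, all conserved currents must be parallel. An algebraic identity then forces the spectrum of the atom to be the one point $\mu$ for which $\beta(\mu)$ is its velocity. So the limit solves a free transport equation, and Theorem 1.1 follows.
3. In particular $|a|\le1$. Data whose determinant is a Blaschke factor are extremal for this inequality, and the first variation shows that they are solitons.

Several ideas are borrowed. Renormalized determinants and their local conservation laws are used in the spirit of Killip and Vişan [KV]. The variation of a chiral determinant goes back to Polyakov and Wiegmann [PW]. The formula in section 2 is a version of Ward's twistor construction, and it resembles Sparling's equation for self-dual fields. It is global because of the reality condition, as in [TU] and [Ma]. Extending a flow to a critical space by an explicit formula is the strategy of [GL]. The factorization in section 7 follows Uhlenbeck [U].

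The paper is organized as follows. In sections 2 and 4 we construct the flow, whose weak continuity is needed later. In section 3 we define the determinant and the currents. In section 5 we show that they decouple along a profile decomposition. We prove Theorem 1.1 in section 6, characterize solitons by their determinants in section 7, and prove Theorem 1.2 in section 8.

## 2. The Lax pair and smooth solutions

Let $\langle X,Y\rangle=-\operatorname{tr}XY$. This form is complex bilinear and is positive on $u(n)$. For pairs of matrices we add the two components. By (1.1), the pair $w=(A,B)$ solves the symmetric hyperbolic system
$$A_v=B_x,\qquad B_u=A_x-[A,B].\tag{2.1}$$
So a smooth solution is determined by its Cauchy data. For a pair $\gamma=(p,q)$ of matrix valued functions, define the vector field
$$j(\gamma)=\langle p,p\rangle\partial_v+\langle q,q\rangle\partial_u-2\langle p,q\rangle\partial_x.$$
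The coefficient of $\partial_t$ in a vector field is called its *density*. Since $\partial_u=\partial_t+\partial_y$ and $\partial_v=\partial_t-\partial_y$, the density of $j(\gamma)$ is $\langle\gamma,\gamma\rangle$.

By (2.1), $j(w)$ is divergence free. It lies in the closed future light cone. The reflected map
$$\hat J(x,y,t)=J(x,-y,t)^{-1}$$
also solves (1.1), and gives a second such current with density $|J_v|^2+|J_x|^2$. One quarter of the sum of the two is the energy current $j^E$. Hence energy is conserved and travels with speed at most one.

Eliminating $\partial_t$ from (1.2) gives $\mathcal D\psi=F\psi$, where
$$\mathcal D=(\lambda^2-1)\partial_x-2\lambda\partial_y,\qquad F=\lambda A+B.$$
We also put $N=1+|\lambda|^2$.

**2.1 Lemma.** *Let $\Theta=\vartheta\,d\bar\lambda$ be a smooth matrix valued form on $S^2$ with $\vartheta(\bar\lambda)^*=-\vartheta(\lambda)$. There is a unique smooth $P$ with $\bar\partial P=P\Theta$ and $P(\infty)=I$. It satisfies $P(\lambda)P(\bar\lambda)^*=I$ and depends smoothly on parameters.*

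PROOF. On row vectors, the map $f\mapsto(\bar\partial f-f\Theta,\ f(\infty))$ is Fredholm of index zero. If $\bar\partial f=f\Theta$, then $f(\lambda)f(\bar\lambda)^*$ is holomorphic on $S^2$, hence constant. If also $f(\infty)=0$, then $f$ vanishes on $\hat{\mathbb R}$. Since $f$ is holomorphic in a local frame, it vanishes identically. So the map is invertible. The same argument shows that $P(\lambda)P(\bar\lambda)^*$ is constant. ∎

Given smooth Cauchy data, let $J_0$ and $F_0$ be the initial values of $J$ and $F$, and put $\zeta=z-t\beta(\lambda)$. The form
$$\Theta=tN^{-2}F_0(\zeta,\lambda)\,d\bar\lambda$$
is smooth on $S^2$ and satisfies the hypothesis of Lemma 2.1. Let $P(z,t,\lambda)$ be the corresponding solution.

**2.2 Proposition.** *The map $J=J_0(x,y-t)P(z,t,0)^{-1}$ is a global smooth solution with the given data. With $\hat P=JPJ_0(\zeta)^{-1}$ we have*
$$N(\partial_t+\beta\cdot\nabla)P=(\bar\lambda B-A)P,\qquad N(\partial_t+\beta\cdot\nabla)\hat P=\lambda(\bar\lambda J_v-J_x)J^{-1}\hat P.\tag{2.2}$$
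*If $r_0(z,\lambda)$ is smooth, holomorphic in $\lambda$, and solves $\mathcal Dr_0=F_0r_0$, then $P\,r_0(\zeta,\lambda)$ is holomorphic in $\lambda$ and solves (1.2).*

PROOF. Put
$$X_0=\partial_{\bar\lambda},\quad X_1=\lambda\partial_x-\partial_u,\quad X_2=\lambda\partial_v-\partial_x,\qquad(c_0,c_1,c_2)=(-t/N^2,\ \bar\lambda/N,\ 1/N).$$
A direct computation gives $X_i\zeta=c_i\cdot(\lambda^2-1,-2\lambda)$ and $X_ic_j=X_jc_i$. Therefore the operators $\nabla_if=X_if+c_ifF_0(\zeta,\lambda)$ commute.

Since $\nabla_0P=0$, the functions $(\nabla_1P)P^{-1}$ and $(\nabla_2P)P^{-1}$ are entire in $\lambda$. They are bounded because $P(\infty)=I$. So they are independent of $\lambda$; call them $A$ and $B$. The relation $[\nabla_1,\nabla_2]P=0$ is (2.1). At $\lambda=0$, the definitions of $A$ and $B$ read $A=J^{-1}J_u$ and $B=J^{-1}J_x$. At $t=0$ we have $P=I$, and applying $\lambda\nabla_1+\nabla_2$ gives $\lambda A+B=F_0$. Thus $J$ solves the Cauchy problem.

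The identity $\bar\lambda\nabla_2-\nabla_1=N(\partial_t+\beta\cdot\nabla)$ gives (2.2). Finally, $X_i(Pr_0(\zeta))=(\nabla_iP)r_0(\zeta)$ gives the last statement. ∎

Let $\mathcal E_0$ be the set of smooth data with $J$ constant and $J_t=0$ outside a compact set. It is invariant under the flow. It is dense in $\mathcal E$, because smooth maps are dense in $H^1(S^2,U(n))$ [SU].

## 3. The determinant and its currents

Let $w\in L^2(\mathbb R^2,u(n)^2)$. For $\lambda\notin\mathbb R$ the operator $\mathcal D$ is elliptic. Put $T=\mathcal D^{-1}$ and $K=K[w]=TF$. This is an operator on $\dot H^{1/2}(\mathbb R^2,\mathbb C^n)$, holomorphic in $\lambda$.

Cwikel's theorem [Cw] says that $f(z)g(-i\nabla)$ lies in the weak Schatten class $\mathfrak S_{4,\infty}$, with norm at most $C\|f\|_4\|g\|_{4,\infty}$. A real linear change of variables with Jacobian $2N|\operatorname{Im}\lambda|$ turns $\mathcal D$ into $\partial_1+i\partial_2$, and $|F|\le N^{1/2}|w|$. Apply the theorem with $f=|F|^{1/2}$ and $g=|\xi|^{-1/2}$. For the equivalent norm $\||\mathcal D|^{1/2}\cdot\|_2$ on $\dot H^{1/2}$, we get
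$$\|K\|_{\mathfrak S_r}\le C_r|\operatorname{Im}\lambda|^{-1/2}\|w\|_2,\qquad r>2.\tag{3.1}$$

We use the following facts about the regularized determinant ([DS], section XI.9). The functions $\det_3(I-K)$ and $\det_3(I-K)\,(I-K)^{-1}$ are holomorphic on $\mathfrak S_3$ and bounded on bounded sets. The first vanishes exactly when $I-K$ is not invertible, and equals $1+O(\|K\|_{\mathfrak S_3}^3)$.

Let $M$ be the self-adjoint Fourier multiplier on pairs with symbol
$$M(\xi)=\begin{pmatrix}2\xi_2/\xi_1&1\\1&0\end{pmatrix}.$$
Its eigenvalues are $\mu_\pm(\xi)=(\xi_2\pm|\xi|)/\xi_1\in\hat{\mathbb R}$, with eigenvectors $(\mu_\pm,1)$. The eigenprojections $\Pi_\pm(\xi)$ are smooth on the unit circle. One checks that $(p_1,q_1)=(\lambda-M)^{-1}w$ is given by $p_1=\partial_xTF$ and $\lambda q_1=p_1+B$.

**3.1 Definition.** For $\lambda\in\mathbb C_+$, put
$$a(\lambda)={\det}_3(I-K)\,\exp\Big(\frac1{8\pi i}\int\langle(\lambda-M)^{-1}w,w\rangle\Big),\qquad Q=-8\pi i\,\frac{a'}a.$$
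Where $a(\lambda)\neq0$, define $\gamma=\gamma[w]=(p,q)\in L^2$ by requiring that the variation of $\log a$ in each direction $\dot w$ be $\frac1{4\pi i}\int\langle\gamma,\dot w\rangle$.

Both $a$ and $\gamma$ are holomorphic in $\lambda$ and real analytic in $w\in L^2$. Translations and dilations leave $a$ unchanged and commute with $w\mapsto\gamma$. We have $\gamma=(\lambda-M)^{-1}w+\gamma^\sharp$, where
$$\int\langle\gamma^\sharp,\dot w\rangle=-4\pi i\operatorname{tr}\big(K^2(I-K)^{-1}K[\dot w]\big).\tag{3.2}$$

From now on $\kappa$ denotes a large multiple of the energy bound under consideration, so that $\|K\|_{\mathfrak S_3}\le1/8$ for $\operatorname{Im}\lambda\ge\kappa$. In that region $a\neq0$, and
$$\|\gamma^\sharp\|_2\le C(\operatorname{Im}\lambda)^{-1/2}\|K\|_{\mathfrak S_3}^2.$$
Hence, as $\tau\to\infty$,
$$a(i\tau)\to1,\qquad i\tau\,\gamma(i\tau)\to w\ \text{ in }L^2.\tag{3.3}$$

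**3.2 Proposition.** *Let $a(\lambda)\ne0$.*

*(i) If $w\in C_c^\infty$, then $\mathcal D\psi=F\psi$ has a unique solution that tends to $I$ at infinity. It is invertible, and $p=\psi_x\psi^{-1}$. The functions $a\psi$ and $a^{n-1}\psi^{-1}$ are holomorphic in $\lambda\in\mathbb C_+$.*

*(ii) For all $w\in L^2$,*
$$\lambda q-p=B,\qquad Q(\lambda)=\int\langle\gamma,\gamma\rangle\,dz.\tag{3.4}$$

*(iii) Along a solution with data in $\mathcal E_0$, the current $j(\gamma)$ is divergence free for $\operatorname{Im}\lambda\ge\kappa$, and $a$ is independent of $t$.*

PROOF. Let $w\in C_c^\infty$ and $\phi=TF$. Then $\psi=I+(I-K)^{-1}\phi$ is smooth, and $\psi-I$ is holomorphic and $O(|z|^{-1})$ near infinity. Also $\det\psi=\exp(T\operatorname{tr}F)$. This gives (i) except for the formula for $p$.

The kernel of $T$ is $1/(2\pi i\,\omega(z-z'))$, where $\omega=2\lambda x+(\lambda^2-1)y$. We have $(I-K)^{-1}T=\psi T\psi^{-1}$ and $KT=[\phi,T]$. So $K^2(I-K)^{-1}T$ has kernel
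$$\frac{\psi(z)\psi(z')^{-1}-I-\phi(z)+\phi(z')}{2\pi i\,\omega(z-z')}.$$
Since $(\mathcal D\psi)\psi^{-1}=\mathcal D\phi$, the linear term of the numerator at the diagonal is $(2\lambda)^{-1}\omega(z-z')(\psi_x\psi^{-1}-p_1)$. Thus the kernel is continuous. Computing the trace on the diagonal, we find that the variation of $\log\det_3(I-K)$ in any complex direction $\dot F\in C_c^\infty$ is
$$\frac1{4\pi i\lambda}\int\langle\psi_x\psi^{-1}-p_1,\dot F\rangle.\tag{3.5}$$
It follows that $p=\psi_x\psi^{-1}$ and $\lambda q=p+B$.

Next write $K=(c\,\partial_x-2\partial_y)^{-1}(A+B/\lambda)$ with $c=\lambda-1/\lambda$. Conjugation by a shear shows that replacing $c$ by $c-2s$ has the same effect on the determinant as replacing $F$ by $F(x+sy,y)$. By (3.5),
$$\partial_\lambda\log{\det}_3(I-K)=-\frac1{4\pi i}\int\Big\langle p-p_1,\ \frac{1+\lambda^{-2}}{2\lambda}\,yF_x+\lambda^{-2}B\Big\rangle.$$
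Now $\mathcal Dp=F_x+[F,p]$, so $\mathcal D\langle p,p\rangle=2\langle p,F_x\rangle$. Integrating against $y$ gives $\int y\langle p,F_x\rangle=\lambda\int\langle p,p\rangle$. The same holds for $p_1$. Hence the last display equals
$$-\frac1{8\pi i}\int\big(\langle p,p\rangle+\langle q,q\rangle-\langle p_1,p_1\rangle-\langle q_1,q_1\rangle\big).$$
The exponential factor of $a$ cancels the last two terms. This proves (3.4) for $w\in C_c^\infty$, and by continuity for all $w$.

For (iii), the function $(\lambda\partial_v-\partial_x-B)\psi$ is annihilated by $\mathcal D-F$ and decays at infinity, so it vanishes. Thus $\psi$ solves (1.2), $q=\psi_v\psi^{-1}$, and $\psi_u\psi^{-1}=\lambda p-A$. The flatness of $d\psi\,\psi^{-1}$, together with $A_v=B_x$, gives
$$p_v=q_x+[q,p],\qquad q_u=p_x-[A,q].$$
These imply $\operatorname{div}j(\gamma)=0$. So $Q$ is conserved for $\operatorname{Im}\lambda\ge\kappa$, and $a$ is conserved by (3.3). ∎

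The first identity in (3.4) has a consequence that will be essential. The $1$-form $\theta_\lambda=\lambda\,dx+\lambda^2du+dv$ satisfies
$$\theta_\lambda(j(\gamma))=\langle\lambda q-p,\lambda q-p\rangle=|B|^2=du(j(w)).\tag{3.6}$$

## 4. The flow on the energy space

**4.1 Lemma.** *Let $J_k$ and $J_k'$ be smooth solutions of bounded energy whose data at time $0$ have the same weak limit in $\mathcal E$. Fix $t\ne0$, and suppose that $J_k(\cdot,t)\to J_*$ and $J'_k(\cdot,t)\to J_*'$ in $L^2_{loc}$. Then $J_*=J_*'$.*

PROOF. Every selection below is made for both sequences. We may assume that the maps converge almost everywhere at times $0$ and $t$. We may also assume that $|w_k(\cdot,0)|^2dz$ converges to a measure, whose set of atoms we call $Y$.

By (3.1) and Montel's theorem, we may assume that $\det_3(I-K[w_k(\cdot,0)])$ converges locally uniformly on $\mathbb C\setminus\mathbb R$. The limit is close to $1$ when $|\operatorname{Im}\lambda|$ is large, so its zero set $Z'$ is countable. For nonreal $\lambda\notin Z'$ the inverses $(I-K)^{-1}$ are bounded for large $k$. Using $L^{4/3}\subset\dot H^{-1/2}$ and $\dot H^{1/2}\subset L^4$, we get
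$$\|\nabla f\|_{4/3}\le C(\lambda)\,\|\mathcal Df-F_k(\cdot,0)f\|_{4/3},\qquad f\in C_c^\infty.\tag{4.1}$$

Put $d_\infty=N^{-1/2}$, $d_0=|\lambda|N^{-1/2}$ and $d_{\mathbb R}=|\operatorname{Im}\lambda|/N$. These are comparable to the spherical distances from $\lambda$ to $\infty$, $0$ and $\hat{\mathbb R}$. Let
$$\ell(X)=\log(1+\|X-I\|)+\log(1+\|X^{-1}-I\|).$$
Integrating (2.2) along lines gives $\|\ell(P_k)\|_{L^2_z}\le Cd_\infty$ and $\|\ell(\hat P_k)\|_{L^2_z}\le Cd_0$. Hence
$$\Lambda_k(z)=\int_{S^2}\Big(d_{\mathbb R}^{-1/2}|w_k(\zeta,0)|^2+d_\infty^{-3}\ell(P_k)^2+d_0^{-3}\ell(\hat P_k)^2\Big)$$
is bounded in $L^1(\mathbb R^2)$. By Fatou's lemma, almost every $z$ has a subsequence along which $\Lambda_k(z)+\Lambda'_k(z)$ is bounded. Fix such a $z$, outside the countable set $Y+t\beta(Z')$, at which the maps converge at time $t$. The forms $\Theta_k$ and $\Theta_k'$ are then bounded in $L^2(S^2)$, and they have the same weak limit $\Theta$.

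We claim that for large $k$,
$$\|f\|_{W^{1,4/3}(S^2)}\le C\big(\|\bar\partial f+\Theta_kf\|_{4/3}+\|f\|_{4/3}\big).\tag{4.2}$$
By a partition of unity, it suffices to treat $f$ supported near a point $\lambda_0$.

- If $\lambda_0\in\hat{\mathbb R}$ or $\zeta(\lambda_0)\notin Y$, then $\Theta_k$ has small $L^2$ norm near $\lambda_0$. It can be absorbed, since $W^{1,4/3}\subset L^4$.
- Otherwise $\lambda_0\notin Z'$. In the coordinate $\zeta$, the operator is a nonzero multiple of $\mathcal D-F_k(\cdot,0)$, with $\lambda$ a function of $\zeta$. Freezing $\lambda$ at $\lambda_0$ costs a small multiple of $\|\nabla f\|_{4/3}$, so (4.1) applies.

Apply (4.2) to $P_k^{-1}$. If its $L^{4/3}$ norm were unbounded, a normalized subsequence would converge in $L^{4/3}$ to a nonzero limit. This is impossible because $\ell(P_k)$ is bounded in $L^2$. So $P_k^{-1}$ is bounded in $W^{1,4/3}$, and so is $P_k$ by the reality condition.

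Along a subsequence, $P_k\to P$ and $P'_k\to P'$ in $L^2$ and almost everywhere, with $\bar\partial P=P\Theta$ and $\bar\partial P'^{-1}=-\Theta P'^{-1}$. Hence $PP'^{-1}\in W^{1,1}$ is holomorphic, and so constant. The weight $d_\infty^{-3}$ is not integrable, while $d_\infty^{-3}(\ell(P)^2+\ell(P')^2)$ is. So the constant is $I$. The limits of $\hat P_k$ and $\hat P'_k$ therefore satisfy $\hat P\hat P'^{-1}=J_*(z)J_*'(z)^{-1}$. The same argument with $d_0$ shows that this matrix is $I$. ∎

**4.2 Proposition.** *The flow of smooth finite energy solutions extends uniquely to a continuous action $\Phi$ of $\mathbb R$ on $\mathcal E$. It conserves $E$ and $a$. Its orbits satisfy (2.1), and the currents $j^E$, $j(w)$ and $j(\gamma)$ for $\operatorname{Im}\lambda\ge\kappa$ are divergence free, in the sense of distributions. If $U_k\to U$ weakly, then $\Phi_tU_k\to\Phi_tU$ weakly, locally uniformly in $t$.*

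PROOF. Let $U_k$ be smooth data tending weakly to $U$. The solutions $J_k$ are precompact in $C_{loc}(\mathbb R,L^2_{loc})$, and $\partial_tA_k=\partial_yA_k+\partial_xB_k$ is bounded in $H^{-1}$. By Lemma 4.1, their Cauchy data at time $t$ converge weakly, locally uniformly in $t$, to a limit $\Phi_tU$ that depends only on $U$.

The group law follows from this uniqueness, and weak continuity follows by a diagonal argument. Taking $U_k\to U$ strongly gives $E(\Phi_tU)\le E(U)$. The group law turns this into an equality. Weak continuity and conservation of energy give strong continuity. The remaining statements pass to the limit from $\mathcal E_0$. ∎

## 5. Decoupling

Let $U_k=(J_k,\partial_tJ_k)$ be a sequence in $\mathcal E$ of bounded energy. Assume that $\partial J_k\rightharpoonup0$, and that the energy outside a fixed disc tends to zero. Write $[f]_{ik}=s_{ik}^{-1}f((\cdot-z_{ik})/s_{ik})$.

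By Gérard's profile decomposition [G2], there is a subsequence and there are parameters satisfying (1.5) such that
$$\partial J_k=\sum_{i\le I_k}[\partial S_i]_{ik}+R_k.\tag{5.1}$$
Here $S_i\in\mathcal E$ is the nonconstant weak limit of $U_k$ in the $i$-th frame, $R_k$ is dispersed, and the squared $L^2$ norms are asymptotically additive. The sequence $I_k$ may be taken to increase as slowly as we wish. Our assumptions force $s_{ik}\to0$, and we may assume that $z_{ik}\to z_i$.

Let $w_i$, $a_i$ and $Q_i$ belong to $S_i$. In any frame, a subsequence of $J_k$ converges boundedly almost everywhere. Multiplying (5.1) by $J_k^{-1}$ therefore gives
$$w_k=\sum_{i\le I_k}[w_i]_{ik}+r_k,$$
where $r_k$ is dispersed and differs by $o(1)$ in $L^2$ from $J_k^{-1}$ times the $(u,x)$ components of $R_k$.

We recall the defect measures of Tartar [Ta] and Gérard [G1]. The commutator of a function in $C_c(\mathbb R^2)$ with a multiplier whose symbol is continuous and homogeneous of degree zero is compact. Consequently, along a subsequence, there is a positive semidefinite $2\times2$ matrix of measures $H$ on $\mathbb R^2\times S^1$ such that
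$$\int\phi\,\big(g(-i\nabla)r_k,r_k\big)\to\int\phi\operatorname{tr}(g\,dH)$$
for all such functions $\phi$ and matrix symbols $g$. Let $h$ be the sum of the images of the two measures $\operatorname{tr}(\Pi_\pm H)$ under $(z,\xi)\mapsto(z,\mu_\pm(\xi))$. It is a positive measure on $\mathbb R^2\times\hat{\mathbb R}$. Finally, put
$$\Delta(\lambda,\mu)=(\lambda-\mu)(\lambda-\bar\mu),\qquad 1/\Delta(\lambda,\infty)=0.$$

**5.1 Proposition.** *For $\operatorname{Im}\lambda\ge\kappa$, the following limits hold against bounded continuous functions:*
$$|w_k|^2\to\sum_i\|w_i\|_2^2\,\delta_{z_i}+\int h(\cdot,d\mu),\tag{5.2}$$
$$\langle\gamma[w_k],\gamma[w_k]\rangle\to\sum_iQ_i(\lambda)\,\delta_{z_i}+\int\frac{h(\cdot,d\mu)}{\Delta(\lambda,\mu)},\tag{5.3}$$
$$|\gamma^\sharp[w_k]|^2\to\sum_i\|\gamma^\sharp[w_i]\|_2^2\,\delta_{z_i}.\tag{5.4}$$
*If all the $w_k$ have the same determinant $a$, then every zero of every $a_i$ is a zero of $a$.*

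PROOF. We make two observations.

(a) *If $r_k$ is dispersed, then $\gamma^\sharp[r_k]\to0$ in $L^2$.* The paraproduct inclusion $\dot H^{1/2}\cdot\dot H^{1/2}\subset\dot B^{1/3}_{3/2,1}$ and duality give
$$\|K[r]\|\le C\|r\|_{\dot B^{-1/3}_{3,\infty}}\le C\|r\|_2^{2/3}\|r\|_{\dot B^{-1}_{\infty,\infty}}^{1/3}.$$
Interpolating with (3.1) shows that $K[r_k]\to0$ in $\mathfrak S_3$. Now use (3.2).

(b) *If $w'_k\rightharpoonup0$, then $\gamma^\sharp[w+w_k']-\gamma^\sharp[w]-\gamma^\sharp[w_k']\to0$ in $L^2$.* By Rellich's theorem, $K[w_k']$ and its adjoint tend to zero strongly. Since $K[w]$ is compact, $K[w]K[w_k']$ and $K[w_k']K[w]$ tend to zero in norm. They are bounded in $\mathfrak S_{5/4}$, so they tend to zero in $\mathfrak S_{3/2}$. Expand (3.2) in a geometric series. Every mixed term contains one of these two products, and (b) follows.

Apply (b) in the first $I$ frames, let $I\to\infty$, and use (a) together with the continuity of $\gamma^\sharp$. If $I_k$ increases slowly enough, we obtain
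$$\gamma[w_k]=\sum_{i\le I_k}[\gamma[w_i]]_{ik}+(\lambda-M)^{-1}r_k+o(1)\quad\text{in }L^2.$$
The cross terms in any quadratic expression tend to zero in $L^1$, by (1.5) and because $(\lambda-M)^{-1}r_k$ is dispersed. With (3.4), this gives (5.2)–(5.4).

For small $\|w_i\|_2$ we have $|a_i-1|\le C\|w_i\|_2^2$, locally uniformly in $\mathbb C_+$. So $\sum Q_i$ converges to a meromorphic function. Integrating (5.3) gives $Q=\sum Q_i+\int dh/\Delta$ on $\mathbb C_+$. The residues of the $a_i'/a_i$ are positive integers and cannot cancel. This proves the last statement. ∎

## 6. The scaling limit

Fix a finite energy solution $J$. Let $Z\subset\mathbb C_+$ be the zero set of $a$, and let $\Sigma=Z\cup\hat{\mathbb R}$, a compact subset of $S^2$. Put
$$V(\mu)=\partial_t+\beta(\mu)\cdot\nabla=\frac{\partial_u+|\mu|^2\partial_v-2\operatorname{Re}\mu\,\partial_x}{1+|\mu|^2}.$$

**6.1 Lemma.** *Let $\sigma$ be a finite real measure on $\Sigma$. If $\int d\sigma=0$, and $\int d\sigma/\Delta(\lambda,\cdot)=0$ for $\operatorname{Im}\lambda\ge\kappa$, then $\sigma=0$.*

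PROOF. The second integral is meromorphic on $\mathbb C_+$, and its residues show that $\sigma|_Z=0$. Then the Cauchy transform of $\sigma|_{\mathbb R}$ is constant, hence zero, so $\sigma|_{\mathbb R}=0$. The total mass takes care of $\infty$. ∎

The next lemma says that two conserved currents are parallel at their common atoms.

**6.2 Lemma.** *Let $(\rho_t,\mathbf k_t)\,dt$ and $(\rho'_t,\mathbf k'_t)\,dt$ be divergence free vector measures on $\mathbb R^2\times(0,\infty)$ whose time slices have bounded total variation. Then for almost every $t$ and every $z$,*
$$\mathbf k_t(\{z\})\,\rho'_t(\{z\})=\rho_t(\{z\})\,\mathbf k'_t(\{z\}).$$

PROOF. For $\Psi\in C_c^\infty(\mathbb R^4)$ we have, as distributions in $t$,
$$\frac d{dt}\iint\Psi\,d\rho_t\,d\rho'_t=\iint\nabla_z\Psi\cdot d\mathbf k_t\,d\rho'_t+\iint d\rho_t\,\nabla_{z'}\Psi\cdot d\mathbf k'_t.$$
This is clear for products, and follows in general by density. Take $\Psi=\chi(z)\,\epsilon\,\phi((z-z')/\epsilon)$ with $\chi,\phi\in C_c^\infty$. As $\epsilon\to0$, $\Psi$ tends to zero uniformly. The functions $\nabla_z\Psi$ and $-\nabla_{z'}\Psi$ tend boundedly to $\chi(z)\nabla\phi(0)\mathbf 1_{z=z'}$. Let $\chi$ run through a countable dense set. ∎

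Let $t_k\to\infty$, and put $J_k(z,t)=J(t_kz,t_kt)$. Along a subsequence, the data of $J_k$ tend weakly to a constant. By Proposition 4.2, $J_k$ tends to this constant in $C_{loc}(\mathbb R,L^2_{loc})$, and $\partial J_k(t)\rightharpoonup0$ for every $t$. The energy outside $|z|\le t+\delta$ tends to zero for each $\delta>0$. So section 5 applies at each time $t\ge0$.

The currents $j^E$, $j(w)$ and $j(\gamma)$ of $J_k$ are divergence free and bounded in $L^\infty_tL^1_z$. Passing to a subsequence, we may assume that they converge to vector measures $j^E$, $j^+$ and $j^\lambda$. We may also assume that their densities converge, for every $t\ge0$, to measures $e_t$, $\rho^+_t$ and $\rho_t^\lambda$ that are weakly continuous in $t$. One subsequence serves for all $\lambda$ with $\operatorname{Im}\lambda>\kappa$, by holomorphy. At $t=0$,
$$\rho_0^+=\|w\|_2^2\,\delta_0,\qquad\rho_0^\lambda=Q(\lambda)\,\delta_0.\tag{6.1}$$

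Put $e=e_t\,dt$, and let $\mathcal S$ be the set of $(z,t)$ such that $z$ is an atom of $e_t$. Apply (5.4) to subsequences at each fixed time, and then use Fatou's lemma in $t$. This shows that every space-time limit of $|\gamma^\sharp[w_k]|^2$ is bounded by $Ce|_{\mathcal S}$. It follows that $|j^+|+|j^\lambda|\le Ce$.

**6.3 Proposition.** *There is a positive measure $f$ on $\mathbb R^2\times(0,\infty)\times\Sigma$ such that*
$$j^+=\int V(\mu)\,f(\cdot,d\mu),\qquad j^\lambda=\int\frac{V(\mu)}{\Delta(\lambda,\mu)}\,f(\cdot,d\mu).\tag{6.2}$$

PROOF. *On $\mathcal S$.* The current $j^E$ lies in the closed future cone. So $j^E=V(\mu)e$ for a measurable function $\mu(z,t)$ with values in $\mathbb C_+\cup\hat{\mathbb R}$. By Lemma 6.2, $j^+=V(\mu)\rho^+$ and $j^\lambda=V(\mu)\rho^\lambda$ on $\mathcal S$. For finite $\mu$,
$$\theta_\lambda(V(\mu))=\frac{\Delta(\lambda,\mu)}{1+|\mu|^2},\qquad du(V(\mu))=\frac1{1+|\mu|^2},$$
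and for $\mu=\infty$ these values are $1$ and $0$. So (3.6) gives
$$\rho_t^\lambda(\{z\})=\frac{\rho_t^+(\{z\})}{\Delta(\lambda,\mu)}$$
for almost every $t$ and every atom $z$.

By Proposition 5.1, the left side extends meromorphically to $\mathbb C_+$, with poles only in $Z$. Hence $\mu\in\Sigma$ whenever $\rho_t^+(\{z\})>0$. Over $\mathcal S$, we define $f$ to be the image of $\rho^+$ on the graph of $\mu$.

*Off $\mathcal S$.* Here $\gamma$ may be replaced by $(\lambda-M)^{-1}w_k$. Since $w_k(t)\rightharpoonup0$ for every $t$, we can form the defect measure $H$ of $w_k$ with $t$ as a parameter. It is a matrix measure on $\mathbb R^2\times(0,\infty)\times S^1$. We claim that $\Pi_+H\Pi_-=0$ over the complement of $\mathcal S$.

Granting this, define $f$ from $\operatorname{tr}(\Pi_\pm H)$ in the way that $h$ was defined. For real $\mu$, the map $j$ sends the unit eigenvector $(\mu,1)/\sqrt{1+\mu^2}$ to $V(\mu)$. So (6.2) follows.

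To prove the claim, let $e_{t_0}(\{z_0\})<\epsilon^2$. By finite speed of propagation, there is a ball $\Omega$ around $(z_0,t_0)$ such that, for large $k$, each time slice of $\Omega$ carries energy less than $\epsilon^2$. Let $\chi,\tilde\chi\in C_c^\infty(\Omega)$, with $0\le\tilde\chi\le1$ and $\tilde\chi=1$ near the support of $\chi$.

The entries of $[A,B]=(J^{-1})_xJ_u-(J^{-1})_uJ_x$ are sums of Jacobians $\{g_1,g_2\}=\partial_xg_1\partial_ug_2-\partial_ug_1\partial_xg_2$. Here $g_1$ and $g_2$ are entries of $J_k^{-1}$ and $J_k$, from which we subtract their constant limits. We have
$$\chi\{g_1,g_2\}=\{\tilde\chi g_1,\chi g_2\}-g_2\{g_1,\chi\}.$$
The last term tends to zero in $L^{6/5}(\mathbb R^3)\subset H^{-1}$. By Poincaré's inequality, as in [Ev],
$$\|\tilde\chi g_1\|_{BMO(\mathbb R^3)}\le C\sup_t\|\partial(\tilde\chi g_1)\|_{L^2_z}\le C\epsilon+o(1).$$
The Jacobian of two $\dot H^1$ functions lies in the Hardy space [CLMS]. By duality, $\|\{g_1,g_2\}\|_{H^{-1}}\le C\|g_1\|_{BMO}\|\partial g_2\|_2$. So by (2.1), $W=\chi w_k$ satisfies
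$$W_t-\begin{pmatrix}\partial_y&\partial_x\\ \partial_x&-\partial_y\end{pmatrix}W=G,\qquad\limsup_k\|G\|_{H^{-1}(\mathbb R^3)}\le C\epsilon\Big(\int\chi^2de\Big)^{1/2}.$$

The spatial operator has symbol $i|\xi|(\Pi_+-\Pi_-)$. Hence the space-time Fourier transforms satisfy $i(\tau\mp|\xi|)\Pi_\pm\hat W=\Pi_\pm\hat G$. At each $(\tau,\xi)$, one of the two factors $\tau\mp|\xi|$ has modulus $|\tau|+|\xi|$. Also $\hat W\to0$ in $L^2$ on bounded sets. For each continuous symbol $g(\xi)$, we conclude that
$$\Big|\int\chi^2\operatorname{tr}(g\,\Pi_+dH\,\Pi_-)\Big|\le C\|g\|_\infty\,\epsilon\int\chi^2de.$$
This bound holds on an open set containing the complement of $\mathcal S$, and $\epsilon$ is arbitrary. The claim follows. ∎

**6.4 Theorem.** *There is a unique finite positive measure $\nu$ on $Z\cup\mathbb R$ with*
$$\int d\nu=\|w\|_2^2,\qquad Q(\lambda)=\int\frac{d\nu(\mu)}{\Delta(\lambda,\mu)}.\tag{6.3}$$
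*Moreover $f=\delta_{t\beta(\mu)}(dz)\,dt\,\nu(d\mu)$. For every $t\ge0$, the measures $\rho_t^+$ and $\rho_t^\lambda$ are the images of $\nu$ and $\nu/\Delta(\lambda,\cdot)$ under $\mu\mapsto t\beta(\mu)$.*

PROOF. The measure $f$ is supported in $|z|\le t$. For a smooth function $\phi(z,t)$ that vanishes for large $t$, define a real measure on $\Sigma$ by
$$\sigma_\phi(d\mu)=-\int_{z,t}(V(\mu)\phi)\,f(dz,dt,d\mu).$$
The conservation laws, with (6.1) and (6.2), give
$$\int d\sigma_\phi=\phi(0,0)\|w\|_2^2,\qquad\int\frac{d\sigma_\phi}{\Delta}=\phi(0,0)Q.$$
If $\phi$ is a decreasing function of $t$ alone with $\phi(0)=1$, then $\nu=\sigma_\phi$ is positive and satisfies (6.3). By Lemma 6.1, $\nu$ is unique, and $\sigma_\phi=\phi(0,0)\nu$ for all $\phi$.

Thus $f$ solves $\partial_tf+\beta(\mu)\cdot\nabla f=0$ with initial value $\delta_0\otimes\nu$. This determines $f$. The formulas for the densities hold for almost every $t$, and hence for every $t$ by continuity.

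Finally, (3.3) and (3.4) give $(i\tau)^2Q(i\tau)\to\|w\|_2^2$. By (6.3) and dominated convergence, this limit is $\nu(\Sigma\setminus\{\infty\})$. So $\nu(\{\infty\})=0$. ∎

PROOF OF THEOREM 1.1. Comparing residues in (6.3) gives $\nu(\{\mu\})=16\pi m(\mu)\operatorname{Im}\mu$ for $\mu\in Z$. Integrating in $\lambda$ and using (3.3) gives (1.3). The limits in Theorem 6.4 do not depend on the sequence $t_k$. So, in the variable $z/t$, the measure $(|J_u|^2+|J_x|^2)\,dz$ converges to $\beta_*\nu$.

Now apply Theorem 6.4 to $\hat J$. The reflection $y\mapsto-y$ takes $\beta(\mu)$ to $\beta(1/\bar\mu)$. Hence $(|J_v|^2+|J_x|^2)\,dz$ converges to $\beta_*\hat\nu$, where $\hat\nu$ has no mass at $0$. The space-time limit of $|J_x|^2$ can be computed from (6.2) for $J$ or for $\hat J$. Comparing the two answers gives $\nu=|\mu|^2\hat\nu$. Adding the two densities gives (1.4). ∎

**6.5 Corollary.** *For every $w\in L^2$, we have $|a|\le1$ on $\mathbb C_+$.*

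PROOF. By (1.3), this holds when $w$ comes from $\mathcal E$. We show that such $w$ are dense. The component $A$ can be prescribed through $J_t$. Let $B\in C_c^\infty$, and translate it so that its support lies in $x<0$. On $x\le0$, solve $J_x=JB$ with $J=I$ far to the left. For $x>0$, put $J(x,y)=J(-\epsilon x,y)$. Then $J$ has finite energy, and $\|J^{-1}J_x-B\|_2^2=\epsilon\|B\|_2^2$. ∎

## 7. Blaschke determinants and Bäcklund transformations

**7.1 Theorem.** *Let $U\in\mathcal E$ have determinant $a=b_\mu^m$. Then $\Phi_tU$ is a soliton with pole $\mu$. If $m=1$, it is a traveling wave with velocity $\beta(\mu)$.*

PROOF. *Step 1: $\gamma$ is rational.* Let $a_\epsilon$ be the determinant of $w+\epsilon\dot w$. For small real $\epsilon$ it has $m$ zeros near $\mu$. Let $B_\epsilon$ be the product of the corresponding factors $b$. Its coefficients are smooth in $\epsilon$.

By Corollary 6.5, $|a_\epsilon/B_\epsilon|\le1$, and this quotient equals $1$ at $\epsilon=0$. So its $\epsilon$-derivative at $0$ is holomorphic with zero real part. It tends to zero as $\lambda\to i\infty$, so it vanishes. Hence the variation of $\log a$ equals that of $\log B_\epsilon$.

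It follows that $\gamma$ is a rational function of $\lambda$ with coefficients in $L^2$. It has poles of order at most $m$ at $\mu$ and $\bar\mu$, and no others. It vanishes at $\infty$ and is skew-Hermitian for real $\lambda$. By (3.3), the $1$-form
$$\alpha=p\,dx+\tfrac12(\lambda p-q-A)\,dy$$
has the same properties. By (3.4), $\alpha(\mathcal D)=F$.

*Step 2: integration of $\alpha$.* Choose $w_k\in C_c^\infty$ tending to $w$. Let $\alpha_k=d\psi_k\,\psi_k^{-1}$, with $\psi_k$ as in Proposition 3.2. It is given by the same formula as $\alpha$. Let $\Gamma$ be a small circle around $\mu$. By Cauchy's formula, $\sup_\Gamma|\alpha_k-\alpha|\to0$ in $L^2(\mathbb R^2)$. Along a subsequence, this also holds on almost every horizontal and vertical line.

Fix a point $z'$ whose two lines have this property. Then for almost every $z$, $\psi_k(z)\psi_k(z')^{-1}$ converges uniformly on $\Gamma$. The limit $r(z,\lambda)$ is the parallel transport of $\alpha$ along either of the two L-shaped paths from $z'$ to $z$. So $r$ is holomorphic on $S^2\setminus\{\mu,\bar\mu\}$, equals $I$ at $\infty$, and satisfies the reality condition.

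The functions $a_k^n\,(\psi_k(z)\psi_k(z')^{-1})^{\pm1}$ are holomorphic inside $\Gamma$. Hence $r^{\pm1}$ has a pole of order at most $nm$ at $\mu$. So $r$ is rational. It is unitary on $\mathbb R$, so its coefficients are bounded in $z$. The two paths show that $dr=\alpha r$. Thus $r\in H^1_{loc}$ and $\mathcal Dr=Fr$.

*Step 3: factorization into smooth simple elements.* Multiply $r$ by $b_\mu^{nm}$, so that it is holomorphic at $\mu$. Suppose that $r=r'g$, where:

- $g$ is a product of smooth simple elements, and $\mathcal Dg=F^gg$ with $F^g$ smooth and of degree one in $\lambda$;
- $r'$ is holomorphic at $\mu$.

We begin with $g=I$. We have $\det r'=b_\mu^d$, and $d$ is constant because $\det r'\in H^1_{loc}$. If $d=0$, then $r'=I$ by Liouville's theorem.

Suppose $d>0$, and work at $\lambda=\mu$. Cut $F$ off to a small disc, on which its $L^2$ norm is small. Neumann series give $\chi,\chi'\in I+L^4$, with gradients in $L^{4/3}$, such that $\mathcal D\chi=F\chi$ and $\mathcal D\chi'=-\chi'F$. By Liouville's theorem, $\chi'\chi=I$. Let $\chi_g$ be a smooth invertible local solution of $\mathcal D\chi_g=F^g\chi_g$. Since $\mathcal Dr'=Fr'-r'F^g$, the matrix $\chi'r'(\mu)\chi_g$ is annihilated by $\mathcal D$, that is, it is holomorphic.

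So $\ker r'(\mu)$ agrees almost everywhere with a nonzero smooth subbundle that is invariant under $\mathcal D-F^g(\mu)$. Let $\pi$ be the projection onto it, and put $\sigma=\pi^\perp+b_\mu\pi$. Then $r'\sigma^{-1}$ is holomorphic at $\mu$, with a smaller $d$. The invariance says that $(\mathcal D\sigma+\sigma F^g)\sigma^{-1}$ has no pole at $\mu$. By the reality condition it has none at $\bar\mu$, so it has degree one in $\lambda$. We may therefore replace $g$ by $\sigma g$. After finitely many steps we reach $r=g$.

*Step 4: the evolution.* Thus $r$ and $w$ are smooth. The map $J(\cdot,0)\,r(\cdot,0)$ is independent of $x$ and has gradient in $L^2$, so it is constant. Hence $U$ is smooth. By Proposition 2.2, $\psi=P\,r(\zeta,\lambda)$ is a rational solution of (1.2) with the required properties.

Let $m=1$. At $t=0$, equation (1.2) shows that $(V(\mu)\psi)\psi^{-1}$ is a constant multiple of $\Delta(\lambda,\mu)q$ plus a polynomial in $\lambda$. Since $q$ has simple poles, this function is entire. It vanishes at $\infty$, so it is zero. The map $J\psi|_{\lambda=0}$ is constant, so $V(\mu)J=0$ at $t=0$. The same holds at every time, because $a$ is conserved. ∎

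## 8. Soliton resolution

PROOF OF THEOREM 1.2. Apply section 5 to the rescaled solutions $J_k$ at time $1$. Let $\nu_i$ be the measure that Theorem 6.4 assigns to the profile $S_i$. It is supported on $\Sigma$, by Proposition 5.1. It is nonzero, because $w_i=0$ and finite energy would make $S_i$ constant.

Compare (5.2) and (5.3) with Theorem 6.4, testing against a function of $z$. By Lemma 6.1, we get an equality of measures on $\mathbb R^2\times\Sigma$:
$$\sum_i\delta_{z_i}\otimes\nu_i+h=\delta_{\beta(\mu)}(dz)\,\nu(d\mu).\tag{8.1}$$
Every term on the left is positive, and $\beta$ is injective. So each $\nu_i$ is concentrated at a single point $\mu_i$, with $\beta(\mu_i)=z_i$. The measure $h$ is concentrated on $\{z=\beta(\mu),\ \mu\in\mathbb R\}$.

If $\mu_i\in\mathbb C_+$, then $a_i=b_{\mu_i}^{m_i}$ by (1.3), and $S_i$ is a soliton by Theorem 7.1. Its energy is given by (1.4). Since $h$ has no mass over $\mathbb C_+$, (8.1) gives $\sum_{\mu_i=\mu}m_i=m(\mu)$. This proves (i) and (ii).

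Call $S_i$ a *null profile* if $\mu_i$ is real. A null profile concentrates on the unit circle, and by (8.1) it can occur only if $\nu$ has a real atom.

Next consider the dispersed remainder $R_k$ in (5.1). The support of $h$ shows that $r_k\to0$ in $L^2(|z|\le c)$ for each $c<1$. Moreover, $\operatorname{tr}(\Pi_\pm H)$ is concentrated where $z=\beta(\mu_\pm(\xi))$. These two sets are disjoint, and $H$ is positive semidefinite. So over the point $\beta(\mu)$, the range of $H$ is the line through $(\mu,1)$. This means that $R_k$ tends to zero in $L^2$ when evaluated on the field
$$(1+\mu^2)^{-1/2}(\mu\partial_x-\partial_u),\qquad\text{where }\beta(\mu)=z/|z|.$$
The same argument for $\hat J$ gives this conclusion for $(1+\mu^2)^{-1/2}(\mu\partial_v-\partial_x)$. It also shows that the $v$ component of $R_k$ tends to zero on $|z|\le c$. The two fields span the same plane as $\partial_t+\partial_r$ and $r^{-1}\partial_\theta$. Hence $R_k$ is outgoing, and tends to zero in $L^2(|z|\le c)$.

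Now move the null profiles into the remainder, and undo the scaling. This proves (iii). It also proves (iv) when $\nu$ has no real atom.

It remains to exclude null profiles along a set of times of density one. Let $E_{sol}$ be the part of the right side of (1.4), with $\phi=1$, that comes from $\mathbb C_+$. Put
$$G(t,\delta)=\int_{|z|\ge(1-\delta)t}\big(|(\partial_t+\partial_r)J|^2+|r^{-1}\partial_\theta J|^2\big)\,dz.$$
The space-time limits of $|A|^2$, $\langle A,B\rangle$ and $|B|^2$ are given by (6.2) and Theorem 6.4. They show that $|\mu B-A|^2/(1+\mu^2)$, with $\beta(\mu)=z/|z|$, has a limit with no mass on the light cone. The same holds for $\hat J$. Therefore
$$\limsup_{T\to\infty}\frac1T\int_T^{2T}G(t,\delta)\,dt$$
is at most a constant times the part of $E_{sol}$ that has speed in $[1-2\delta,1)$. This tends to zero with $\delta$.

Choose $\delta(t)\to0$ so slowly that two conditions hold. First, the averages of $G(t,\delta(t))$ over $[T,2T]$ tend to zero. Second, the energy in $|z|\le(1-\delta(t))t$ has upper limit at most $E_{sol}$; this is possible by (1.4). By the first condition, $G(t,\delta(t))\to0$ along a set $\mathcal T$ of density one.

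Let $t_k\in\mathcal T$, and suppose that a null profile $S$ occurs. By (i) and (ii), the solitons already carry energy $E_{sol}$ in the region $|z|\le(1-\delta(t_k))t_k$. So the part of $\partial J(t_k)$ in that region has weak limit zero in the frame of $S$. Outside that region, $G\to0$. Thus $\partial S$ vanishes on a fixed null plane. This plane contains a spatial direction and $S$ has finite energy, so $\nabla S=0$. The null direction then gives $S_t=0$. This contradicts the fact that $S$ is nonconstant, and proves (iv). ∎
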